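# Explicit embeddings of $\ell_p^n$ into $\ell_r^{O(n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derandomize the Johnson–Schechtman theorem. For all $0<r<p<2$ and $\varepsilon>0$, a deterministic polynomial-time algorithm constructs a $(1+\varepsilon)$-embedding of $\ell_p^n$ into $\ell_r^{Cn}$. We also construct embeddings into $\ell_r^{(1+\eta)n}$ whose distortion has the optimal exponent in $\eta$, throughout the same range of $p$ and $r$. Both results follow from a simulation of $n$ independent $p$-stable variables on a probability space with $O(n)$ points. For $p=2$, we reduce the dimension of explicit almost isometric embeddings into $\ell_1$ from Indyk's $n\exp(O((\log\log n)^2))$ to $n\exp(O(\log\log n\cdot\log\log\log n))$.

## 1. Introduction

A family of matrices is *explicit* if a deterministic algorithm produces it in time polynomial in $n$. In algorithmic statements, the exponents and accuracy parameters are fixed rational numbers.

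### Previous results

Figiel, Lindenstrauss and Milman [FLM] proved that $\ell_2^n$ embeds almost isometrically into $\ell_1^{Cn}$. Kashin [Kas] obtained bounded distortion in dimension $(1+\eta)n$.

Johnson and Schechtman [JS1] proved that $\ell_p^n$ embeds almost isometrically into $\ell_r^{Cn}$ for $0<r<p<2$, $r\le1$. See [Pi] for another approach and [BLM] for $r>1$. Embeddings in dimension $(1+\eta)n$ were obtained in [NZv] and, with bounded distortion, in [JS2]. For $r\le1$, Friedland and Guédon [FG] gave a concrete random matrix with $(1+\eta)n$ rows and distortion
$$O\big((\eta^{-1}\log(1+\eta^{-1}))^{1/r-1/p}\big).$$
Linear dimension is now also known for arbitrary subspaces of $L_p$, $1\le p<2$, embedded into $\ell_p^N$ [RR, DK]. None of these results provides an explicit embedding.

Constructing such embeddings explicitly is a long-standing problem; see [GMM, Bh] for its status.

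- For $p=2$, the best almost isometric construction is due to Indyk [In], in dimension $n\exp(O((\log\log n)^2))$. In linear dimension, Guruswami, Lee and Razborov [GLR] obtain distortion $(\log n)^{O(\log\log\log n)}$.
- For $p<2$, Karnin [Kar] constructed subspaces of proportional dimension on which the normalized $\ell_p$ and $\ell_r$ norms are equivalent; see also [GMM]. These are not copies of $\ell_p^n$. They have bounded stable type $p$ constant, so they cannot contain the spaces $\ell_p^k$ uniformly.

To my knowledge, no explicit embedding of $\ell_p^n$ into $\ell_r^{O(n)}$ with bounded distortion was known for any pair $r<p\le2$.

### New results

**Theorem 1.** Let $0<r<p<2$ and $0<\varepsilon<1$. There is an explicit linear map $T:\mathbb R^n\to\mathbb R^N$, with $N\le C(p,r,\varepsilon)\,n$, such that
$$(1-\varepsilon)\|x\|_p\le\|Tx\|_r\le(1+\varepsilon)\|x\|_p\qquad(x\in\mathbb R^n).$$

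**Theorem 2.** Let $0<r<p<2$, $\zeta>0$ and $0<\eta\le1/2$. Put
$$e_{p,r}=\Big(\frac1r-\frac1p\Big)\max\Big\{1,\frac r{2-r}\Big\}.$$

(a) There is an explicit embedding of $\ell_p^n$ into $\ell_r^N$, $N\le(1+\eta)n$, with distortion at most $C\eta^{-e_{p,r}-\zeta}$. It is constructed in time $Cn^C+\exp(C\eta^{-C})$. Here $C=C(p,r,\zeta)$.

(b) If $n\ge\eta^{-\max\{1,r/(2-r)\}}$, every linear embedding of $\ell_p^n$ into $\ell_r^N$, $N\le(1+\eta)n$, has distortion at least $c(p,r)\eta^{-e_{p,r}}$.

For $r\le1$, part (a) derandomizes [FG], with $\eta^{-\zeta}$ in place of the logarithmic factor. The range $r>1$, where the exponent changes, is not covered by [FG]. Part (b) is a standard type argument, included to show that the exponent is optimal.

Our constants blow up as $p\to2$, and the problem of explicit Euclidean embeddings in linear dimension remains open. A separate argument improves Indyk's bound.

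**Theorem 3.** For every $\varepsilon>0$ and $n\ge n_0(\varepsilon)$, there is an explicit embedding of $\ell_2^n$ into $\ell_1^N$ with distortion at most $1+\varepsilon$ and
$$N\le n\exp(C\log\log n\cdot\log\log\log n).$$

Theorems 1 and 2 come from a result about characteristic functions. A *sample* is a symmetrically distributed random vector $Y$ with rational coordinates, defined on a uniform probability space whose cardinality is a power of two. We call this cardinality the *size* $|Y|$, and write
$$\varphi_Y(x)=\mathbb E e^{i\langle Y,x\rangle}=\mathbb E\cos\langle Y,x\rangle,\qquad \Delta_Y(x)=1-\varphi_Y(x).$$
For $0<s<p<2$ and $1\le m\le n$, put
$$[x]_{s,m}=\max\{\|x\|_p,\ m^{1/p-1/s}\|x\|_s\},\qquad \nu(s)=\max\{0,2-2/s\},$$
and let $a_p=\int_0^\infty(1-\cos v^{-1/p})\,dv$. By Hölder's inequality, $[x]_{s,m}=\|x\|_p$ when $x$ has at most $m$ nonzero coordinates.

**Theorem 4.** Let $0<s<p<2$ and $\varepsilon,\zeta\in(0,1)$. For integers $1\le m\le n$, one can deterministically construct a sample $Z$ in $\mathbb R^n$ such that
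$$|Z|\le Cm(n/m)^{\nu(s)+\zeta}$$
and
$$\big|\varphi_Z(x)-e^{-a_p\|x\|_p^p}\big|\le\varepsilon\,[x]_{s,m}^s\qquad(x\in\mathbb R^n).\tag{1}$$
The running time is at most $Cn^C+\exp(C(n/m)^C)$, where $C=C(p,s,\varepsilon,\zeta)$.

For $m=n$, this simulates all linear forms in $n$ independent $p$-stable variables using $\log_2n+O(1)$ random bits.

### The idea

A vector of independent stable variables is a sum of independent Poisson jumps of all sizes. This representation also underlies [Pi, FG]. Group the jumps by size, so that the $j$th group contains about $2^j$ jumps.

We simulate the jumps of the $j$th group on spaces with only $n2^{-\gamma j+o(j)}$ points, where $\gamma>0$ because $p<2$. A lossless expander separates the large coordinates of $x$, and a short family of sign vectors suppresses the small ones. We then add the groups almost independently, at a cost of a factor $2^{o(j)}$ for the $j$th group. The size of the sum is governed by a maximum over $j$, so it is $O(n)$.

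## 2. Quoted results

We use the following five facts. The constants are absolute, and graphs may have multiple edges.

**(F1) Spectral expanders.** Let $M$ be a power of four and $0<\lambda\le1/2$. In time polynomial in $M/\lambda$ one can construct a regular graph on $M$ vertices, of degree a power of two at most $\lambda^{-C}$, whose normalized adjacency operator has norm at most $\lambda$ on functions of mean zero. (Take powers of the Margulis–Gabber–Galil graphs [HLW, §8].)

**(F2) Lossless expanders** [CRVW, Theorem 7.3]. Let $n>M$ be powers of two, $t=\log_2(n/M)$, and $0<\xi\le1/2$. There is a bipartite graph with $n$ left vertices, $M$ right vertices and left degree
$$D\le\exp(C\log^3(2t/\xi)),$$
a power of two, in which every left set $S$ with $|S|\le\xi M/(CD)$ has at least $(1-\xi)D|S|$ neighbours. It can be constructed in time polynomial in $nD/\xi$.

**(F3) Sign matrices** [BDDW]. Let $K\ge2$, $1\le h\le K$ and $B\ge Ch\log K$. There is $\Phi\in\{\pm1\}^{B\times K}$ with $B^{-1/2}\|\Phi z\|_2\le2\|z\|_2$ for every $z$ having at most $h$ nonzero coordinates.

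The last two facts are needed only for Theorem 3. Distances between probability distributions are total variation distances.

**(F4) Extractors** [GUV]. Let $1\le k\le b$ be integers and $0<\delta\le1/2$. There is a polynomial-time computable map
$$\mathrm{Ext}:\{0,1\}^b\times[A]\to\{0,1\}^{\lfloor k/2\rfloor},$$
where $A\le(b/\delta)^C$ is a power of two, with the following property. If all atoms of $X$ have mass at most $2^{-k}$, and $a$ is uniform and independent of $X$, then $\mathrm{Ext}(X,a)$ is within $\delta$ of uniform.

**(F5) Dvoretzky–Milman theorem** [FLM]. Let $f\le\|\cdot\|_2$ be a norm on $\mathbb R^k$ with spherical mean $\bar f\ge1/2$, and let $0<\theta<1/2$. There is a subspace of dimension $\lfloor c\theta^3k\rfloor$ on whose unit sphere $|f-\bar f|\le\theta$.

We also use $1-\cos t\le\min\{2,t^2/2\}\le2|t|^q$ for $0<q\le2$.

## 3. Adding samples

The next construction is the generator of Impagliazzo, Nisan and Wigderson [INW], run on an unbalanced tree. The error is measured relative to a total weight, in the spirit of [BRRY].

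**Lemma 5.** Let $Y_1,\dots,Y_L$ be samples in $\mathbb R^n$ and $0<\tau\le1/2$. There is a sample $Z$ with
$$|Z|\le\max_l\ |Y_l|\exp(C\log^2(2l/\tau))$$
and
$$\Big|\varphi_Z(x)-\prod_l\varphi_{Y_l}(x)\Big|\le2\tau\sum_l\Delta_{Y_l}(x)\qquad(x\in\mathbb R^n).$$
It is constructed in time polynomial in the input length and the displayed size bound.

*Proof.* First consider two samples $X,Y$. By repeating points, realize both on a common set whose cardinality is a power of four and at most $2\max\{|X|,|Y|\}$. Choose a uniform directed edge $(\omega,\omega')$ of the graph in (F1), and an independent sign, and put
$$X\oplus_\lambda Y=\pm\big(X(\omega)+Y(\omega')\big).$$
This sample has size at most $\lambda^{-C}\max\{|X|,|Y|\}$. The variance of $e^{i\langle X,x\rangle}$ is $1-\varphi_X^2\le2\Delta_X$. The spectral bound therefore gives
$$|\varphi_{X\oplus_\lambda Y}-\varphi_X\varphi_Y|\le2\lambda\sqrt{\Delta_X\Delta_Y}\le\lambda(\Delta_X+\Delta_Y).\tag{2}$$

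Encode $l$ by $\lfloor\log_2l\rfloor$ zeros followed by its binary expansion. This prefix-free code defines a binary tree whose $l$th leaf has depth at most $2\log_2l+1$. Put $Y_l$ at that leaf. At a node of depth $t\ge0$ with two children, combine their samples using $\lambda_t=\tau2^{-t-1}$. At a node with one child, copy its sample. Let $Z$ be the sample at the root. Multiplying the factors $\lambda_t^{-C}$ along each path proves the size bound.

Fix $x$. For a node, let $W$ be the sum of $\Delta_{Y_l}(x)$ over its leaves. Let $E$ be the absolute difference between its characteristic function and the product of $\varphi_{Y_l}(x)$ over its leaves. Characteristic functions have modulus at most one, so the node's own $\Delta$ is at most $W+E$. Thus (2) gives, in terms of the two children,
$$E\le E_1+E_2+\lambda_t(W_1+E_1+W_2+E_2).$$
Since $W=W_1+W_2$, this says
$$E+W\le(1+\lambda_t)\big((E_1+W_1)+(E_2+W_2)\big).$$
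At the leaves $E=0$. Hence at the root $E+W\le e^\tau W$, and $E\le2\tau W$. ∎

## 4. Short families of signs

We need a classical family of incoherent bases.

**Lemma 6.** Let $B\ge2$ be a power of two, and give $\mathbb F_B$ the uniform probability. Put
$$\chi_{a,b}(t)=(-1)^{\mathrm{Tr}(at+bt^3)}\qquad(a,b,t\in\mathbb F_B).$$
For each $b$, the functions $(\chi_{a,b})_a$ form an orthonormal basis of $L_2(\mathbb F_B)$. The Gram matrix of any subfamily of at most $\lceil\sqrt B\rceil$ of the $\chi_{a,b}$ has norm at most $3$.

*Proof.* The first assertion is orthogonality of characters. For $b\ne0$,
$$(\mathbb E\chi_{a,b})^2=\mathbb E_{u,t}\,\chi_{a,b}(t)\chi_{a,b}(t+u)=\mathbb E_u\,\chi_{a,b}(u)\,\mathbb E_t(-1)^{\mathrm{Tr}((bu+b^2u^4)t^2)}.$$
The inner mean vanishes unless $bu+b^2u^4=0$, which has at most four solutions. So $|\mathbb E\chi_{a,b}|\le2/\sqrt B$. Since $\chi_{a,b}\chi_{a',b'}=\chi_{a+a',b+b'}$, all off-diagonal Gram entries have modulus at most $2/\sqrt B$. Apply Gershgorin's theorem. ∎

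Call a sample $\sigma$ with values in $\{\pm1\}^K$ *$(q,\mu)$-good* if
$$\big(\mathbb E\langle\sigma,z\rangle^2\big)^{1/2}\le2\|z\|_2+\mu\|z\|_q\qquad(z\in\mathbb R^K).$$
Fix $0<s<p<2$, and put
$$\alpha=\max\Big\{\frac12,\frac{2p}{p+2}\Big\}<1,\qquad \nu=\nu(s),\qquad \kappa=\min\Big\{2,\frac{2s}{2-s}\Big\}.$$
Checking the cases $s\le1$ and $s>1$ separately gives
$$\frac1\kappa=\frac1s-\frac12+\frac\nu2,\qquad \frac{\kappa\nu}2=\nu,\qquad \nu+\kappa\Big(\frac1s-\frac12\Big)=1.\tag{3}$$

**Lemma 7.** Let $K\ge2$ and $0<\mu\le1$.

(a) A $(p,\mu)$-good sample of size at most $8\mu^{-2}K^\alpha$ can be constructed in time polynomial in $K/\mu$.

(b) An $(s,\mu)$-good sample of size at most $C\mu^{-\kappa}K^\nu\log K$ can be constructed in time $\exp(K^C)$.

Only part (a) is needed for Theorem 1.

*Proof.* (a) Let $B$ be the least power of two with $B\ge(2K/\mu^2)^\alpha$. Then $B^2\ge K$. Choose $K$ functions from $\lceil K/B\rceil$ of the bases in Lemma 6. Let $\sigma$ be their vector of values at a uniform point, multiplied by an independent sign. Its size is $2B\le8\mu^{-2}K^\alpha$.

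If $B\ge K$, the coordinates of $\sigma$ are orthonormal and we are done. Otherwise write $z=z'+z''$, where $z'$ consists of the $k=\lceil\sqrt B\rceil$ coordinates of largest modulus. Lemma 6 gives $\mathbb E\langle\sigma,z'\rangle^2\le3\|z\|_2^2$.

Since $\|z''\|_\infty\le k^{-1/p}\|z\|_p$, we have $\|z''\|_2^2\le k^{1-2/p}\|z\|_p^2$. We used at most $2K/B$ orthonormal systems, so
$$\mathbb E\langle\sigma,z''\rangle^2\le\frac{2K}B\|z''\|_2^2\le2KB^{-(1/2+1/p)}\|z\|_p^2\le\mu^2\|z\|_p^2.$$
The last step uses $1/2+1/p\ge1/\alpha$.

(b) Let $h=\min\{K,\lceil(2K^{\nu/2}/\mu)^\kappa\rceil\}$. By exhaustive search, find a matrix as in (F3) with $B=O(h\log K)$ a power of two. Each candidate is checked by at most $2^K$ tests of positive semidefiniteness. Let $\sigma$ be a uniform row, multiplied by an independent sign. The size bound follows from (3).

If $h=K$, we are done. Otherwise split $z$ into blocks $z_1,z_2,\dots$ of $h$ coordinates, in decreasing order of modulus, as in [FG]. Then $\|z_{l+1}\|_2\le h^{1/2-1/s}\|z_l\|_s$, and there are at most $K/h$ blocks after the first. Therefore
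$$\sum_{l\ge2}\|z_l\|_2\le h^{1/2-1/s}(K/h)^{\max\{0,1-1/s\}}\|z\|_s=K^{\nu/2}h^{-1/\kappa}\|z\|_s\le\frac\mu2\|z\|_s.$$
Apply (F3) to each block and use the triangle inequality. ∎

## 5. Jumps of one size

Suppose each coordinate independently receives jumps $\pm1$ at rate $\rho$. The resulting characteristic function is $\exp(-\rho\sum_i(1-\cos x_i))$. We now reproduce its first-order term. The use of unique neighbours is familiar from sparse recovery [BGIKS].

**Lemma 8.** Let $0<p,q<2$ and $0<\delta\le1/2$. Let $n$, $K\ge2$ and $1/\rho\ge2$ be powers of two with $2\rho n\le K$. Let $\sigma$ be a $(q,\mu)$-good sample in $\{\pm1\}^K$. Put
$$H=H(K,\delta)=\Big\lceil\exp\Big(C_p\log^3\frac{2\log_2K}{\delta}\Big)\Big\rceil,$$
with $C_p$ sufficiently large. There is a sample $Y$ in $\mathbb R^n$, with $|Y|\le H|\sigma|/\rho$, such that
$$\Big|\Delta_Y(x)-\rho\sum_{i=1}^n(1-\cos x_i)\Big|\le17\delta\rho\|x\|_p^p+4\delta^{-1}\mu^q\rho\|x\|_q^q\tag{4}$$
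whenever $\rho\|x\|_p^p\le1/H$. It is constructed in time polynomial in $nKH|\sigma|/\rho$.

*Proof.* Put $\beta=\delta^{2/(2-p)}$ and $\xi=\delta\beta^p$.

**The graph.** We construct a bipartite graph with left side $[n]$ and left degree $D\le H$, a power of two, such that:

1. there are exactly $D/\rho$ right vertices, each of degree at most $K$;
2. every $S\subset[n]$ with $|S|\le\beta^{-p}/(H\rho)$ has at least $(1-\xi)D|S|$ neighbours.

If $\rho n\le1$, take a matching and add isolated right vertices.

Otherwise apply (F2) with $M=1/(2\rho)$. Here $t\le\log_2K$. For large $C_p$ we have $H\ge2CD\beta^{-p}/\xi$, which gives property 2. Split the right vertices into vertices of degree at most $2\rho n$. This cannot decrease the number of neighbours of a set, and it requires at most
$$M+\frac{Dn}{2\rho n}\le\frac D\rho$$
vertices. Add isolated vertices to obtain property 1.

**The sample.** For a right vertex $b$, let $x^b\in\mathbb R^K$ list the coordinates of $x$ along the edges at $b$, padded with zeros. Choose $b$ uniformly and independently of $\sigma$. Define $Y$ by
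$$\langle Y,x\rangle=\langle\sigma,x^b\rangle.$$
It has size $D|\sigma|/\rho$. For every function $f$ with $f(0)=0$,
$$\mathbb E_b\sum_{k=1}^Kf(x^b_k)=\rho\sum_{i=1}^nf(x_i).\tag{5}$$

Now suppose $w:=\rho\|x\|_p^p\le1/H$. Let $S=\{i:|x_i|>\beta\}$, $y=x\mathbf 1_S$ and $z=x-y$. Then $\rho|S|\le\beta^{-p}w$, so property 2 applies to $S$.

**Large coordinates.** By property 2, at most $2\xi D|S|$ edges from $S$ share their right endpoint with another edge from $S$.

A right vertex receiving exactly one edge from $S$ contributes equally to $\Delta_Y(y)$ and to $\rho\sum_{i\in S}(1-\cos x_i)$. The other right vertices contribute a total between $0$ and $4\xi\rho|S|$ to each expression. Hence
$$\Big|\Delta_Y(y)-\rho\sum_{i\in S}(1-\cos x_i)\Big|\le4\xi\rho|S|\le4\delta w.\tag{6}$$
In particular, $\Delta_Y(y)\le2w+4\delta w\le4w$.

**Small coordinates.** We have $\rho\|z\|_2^2\le\beta^{2-p}w=\delta^2w$. Thus
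$$\rho\sum_{i\notin S}(1-\cos x_i)\le\delta^2w/2.\tag{7}$$
For each $b$, goodness of $\sigma$ gives
$$\mathbb E_\sigma(1-\cos\langle\sigma,z^b\rangle)\le\min\{2,\ 4\|z^b\|_2^2+\mu^2\|z^b\|_q^2\}\le4\|z^b\|_2^2+2\mu^q\|z^b\|_q^q.$$
Averaging with (5), we obtain
$$\Delta_Y(z)\le4\delta^2w+2\mu^q\rho\|x\|_q^q.$$

**Combining the two parts.** The function $\sqrt{2\Delta_Y(x)}=\|1-e^{i\langle Y,x\rangle}\|_{L_2}$ is even and subadditive. Therefore
$$\begin{aligned}|\Delta_Y(x)-\Delta_Y(y)|&\le2\sqrt{\Delta_Y(y)\Delta_Y(z)}+\Delta_Y(z)\\&\le\delta\Delta_Y(y)+2\delta^{-1}\Delta_Y(z)\\&\le12\delta w+4\delta^{-1}\mu^q\rho\|x\|_q^q.\end{aligned}$$
Together with (6) and (7), this proves (4). ∎

## 6. Proof of Theorem 4

We may assume that $n$ and $m$ are powers of two. Indeed, round both up and pad $x$ with zeros; increasing $m$ does not increase $[x]_{s,m}$.

Fix an integer $R\ge(2/\varepsilon)^{1/s}$. Inequality (1) is trivial if $[x]_{s,m}>R$. Let $\tau\le1/2$ be a negative power of two, to be chosen in terms of $p,s,\varepsilon$ only.

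### The construction

We discretize the identity
$$a_p|t|^p=\int_0^\infty\big(1-\cos(tv^{-1/p})\big)\,dv\tag{8}$$
on the interval $[\tau/m,1/\tau)$. For $0\le j<\log_2(m/\tau^2)$, put
$$v_j=\frac{\tau2^j}m,\qquad K_j=\frac{2^{j+1}n}m,\qquad \delta_j=\frac\tau{(j+1)^2},\qquad H_j=H(K_j,\delta_j).$$
Let $L_j$ be the least power of two that is at least $\tau^{-2}R^2H_j$, and put $\rho_j=v_j/L_j$. Then $\rho_j\le1/2$ and $2\rho_jn\le K_j$.

Choose a $(q_j,\mu_j)$-good sample $\sigma_j$ in $\{\pm1\}^{K_j}$ as follows.

- If $2^{j(1-\alpha)/2}\ge n/m$, use Lemma 7(a), with $q_j=p$ and $\mu_j=\delta_j^{2/p}$.
- Otherwise use Lemma 7(b), with $q_j=s$ and $\mu_j=\delta_j^{2/s}2^{-j(1/s-1/p)}$.

When $m=n$, only the first case occurs. Let $Y_j$ be the sample given by Lemma 8 for $\rho_j,K_j,\delta_j,\sigma_j$.

Divide the $j$th *band* $[v_j,2v_j)$ into $L_j$ intervals of length $\rho_j$. For each such interval $I$, choose a rational $u_I>0$ with $u_I^{-p}\in I$, and put $Y_I=u_IY_j$. List all the intervals from left to right. Let $Z$ be the sample obtained from the $Y_I$ by Lemma 5, with parameter $\tau$.

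### Accuracy

Fix $x$ with $X:=[x]_{s,m}\le R$. In this subsection, constants depend on $p,s,R$, but not on $\tau,n,m,x$. Note that $\|x\|_p^p$ and $\|x\|_2^2$ are at most $CX^s$. Write
$$\Delta_I=\Delta_{Y_I}(x),\qquad \psi_I=|I|\sum_i(1-\cos u_Ix_i).$$

Let $I$ lie in band $j$. Since $u_I\le v_j^{-1/p}$,
$$\rho_j\|u_Ix\|_p^p\le\|x\|_p^p/L_j\le1/H_j.$$
So Lemma 8 applies to $u_Ix$. If $q_j=p$, then
$$\mu_j^p\rho_j\|u_Ix\|_p^p\le C\delta_j^2X^s/L_j.$$
If $q_j=s$, then
$$\mu_j^s\rho_j\|u_Ix\|_s^s\le\frac{\delta_j^2}{L_j}(2^{-j}v_j)^{1-s/p}\|x\|_s^s\le\frac{\delta_j^2}{L_j}X^s.$$
In both cases, (4) gives $|\Delta_I-\psi_I|\le C\delta_jX^s/L_j$. Also $\psi_I\le2R^p/L_j$. It follows that
$$\sum_I|\Delta_I-\psi_I|\le C\tau X^s,\qquad \max_I\Delta_I\le C\tau.\tag{9}$$

Next we compare $\sum_I\psi_I$ with (8). Put $g(v)=1-\cos v^{-1/p}$ and
$$\varepsilon_0(\tau)=\int_0^\infty\sup_{|c-1|\le\tau}|g(cv)-g(v)|\,dv.$$
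The integrand is at most $C\min\{1,v^{-2/p}\}$. By dominated convergence, $\varepsilon_0(\tau)\to0$ as $\tau\to0$.

For $v\in I$ we have $|u_I^{-p}/v-1|\le\tau$. Hence, for every real $t$,
$$\Big|\sum_I|I|(1-\cos u_It)-a_p|t|^p\Big|\le\varepsilon_0(\tau)|t|^p+2|t|^s\int_0^{\tau/m}v^{-s/p}\,dv+\frac{t^2}2\int_{1/\tau}^\infty v^{-2/p}\,dv.$$
Sum this over $t=x_1,\dots,x_n$ and use (9). For $W=\sum_I\Delta_I$, we obtain
$$\big|W-a_p\|x\|_p^p\big|\le C\big(\varepsilon_0(\tau)+\tau^{1-s/p}+\tau^{2/p-1}+\tau\big)X^s.\tag{10}$$
In particular, $W\le CX^s$.

For $0\le d\le2$ we have $|1-d|\le1$ and $|e^{-d}-(1-d)|\le d^2/2$. Thus Lemma 5 and (9) give
$$|\varphi_Z(x)-e^{-W}|\le2\tau W+\frac12\sum_I\Delta_I^2\le C\tau X^s.$$
Together with (10), this proves (1) once $\tau=\tau(p,s,\varepsilon)$ is small enough. Fix such a $\tau$.

### Size

Constants may now depend on $\tau$. Let $Q_j$ denote a quantity, possibly changing from line to line, that is at most
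$$\exp\big(C\log^6(2\log_2K_j)\big).$$
For each $c>0$ we have $Q_j\le C_cK_j^c$.

In the first case of the construction,
$$|\sigma_j|\le Q_jK_j^\alpha\le Q_j2^{j(1+\alpha)/2}.$$
In the second case,
$$|\sigma_j|\le Q_j(n/m)^\nu2^{j\theta},\qquad \theta=\nu+\kappa\Big(\frac1s-\frac1p\Big).$$
By (3) and $p<2$, we have $\theta<1$. Put $\gamma=\min\{(1-\alpha)/2,\,1-\theta\}>0$. In both cases,
$$|Y_j|\le\frac{H_jL_j}{v_j}|\sigma_j|\le Q_j\,m(n/m)^\nu2^{-\gamma j}.$$

An interval in band $j$ has position at most
$$L_0+\dots+L_j\le\exp\big(C\log^3(2\log_2K_j)\big)$$
in our list. Its overhead in Lemma 5 is therefore at most $Q_j$. Taking $c=\min\{\gamma,\zeta\}$, we conclude that
$$|Z|\le Cm(n/m)^\nu\max_j K_j^c2^{-\gamma j}\le Cm(n/m)^{\nu+\zeta}.$$

### Running time

The number of intervals and the sizes of all samples are polynomial in $n$. Each $u_I$ can be chosen with $O(\log 2n)$ bits. Exhaustive search is used only when $2^j<(n/m)^{2/(1-\alpha)}$, and then $K_j\le2(n/m)^C$. This gives the stated running time. ∎

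## 7. Proofs of Theorems 1 and 2

The following is an explicit counterpart of the restricted isomorphism property of [FG].

**Proposition 9.** Let $0<r<p<2$ and $\varepsilon,\zeta\in(0,1)$. For $1\le m\le n$, one can construct a matrix $A$ with at most $Cm(n/m)^{\nu(r)+\zeta}$ rows such that
$$\big|\|Ax\|_r^r-\|x\|_p^r\big|\le\varepsilon[x]_{r,m}^r\qquad(x\in\mathbb R^n).$$
The running time is at most $Cn^C+\exp(C(n/m)^C)$.

*Proof.* Choose $s\in(r,p)$ with $\nu(s)\le\nu(r)+\zeta/2$. Take $Z$ from Theorem 4, with parameters $\varepsilon'$ and $\zeta/2$. By scaling, there are constants $c_r,b_{p,r}\in(0,\infty)$ such that
$$|y|^r=c_r\int_0^\infty\frac{1-\cos ty}{t^{1+r}}\,dt,\qquad b_{p,r}\|x\|_p^r=c_r\int_0^\infty\frac{1-e^{-a_pt^p\|x\|_p^p}}{t^{1+r}}\,dt.$$
Applying (1) to $tx$ gives
$$\big|\mathbb E|\langle Z,x\rangle|^r-b_{p,r}\|x\|_p^r\big|\le c_r\int_0^\infty\frac{\min\{2,\varepsilon't^s[x]_{s,m}^s\}}{t^{1+r}}\,dt=C_{r,s}(\varepsilon')^{r/s}[x]_{s,m}^r.$$
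Hölder interpolation between $r$ and $p$ gives $[x]_{s,m}\le[x]_{r,m}$. Choose $\varepsilon'$ small. Let the rows of $A$ be the values $Z(\omega)$, multiplied by a sufficiently accurate rational approximation of $(b_{p,r}|Z|)^{-1/r}$. ∎

**Proof of Theorem 1.** Take $m=n$ in Proposition 9. Then $[x]_{r,n}=\|x\|_p$, there are at most $Cn$ rows, and the running time is polynomial. Adjust $\varepsilon$. ∎

**Proof of Theorem 2(a).** Note that $1/(1-\nu(r))=\max\{1,r/(2-r)\}$. Choose $\zeta'>0$ so small that
$$\lambda:=1-\nu(r)-\zeta'>0,\qquad (1/r-1/p)/\lambda\le e_{p,r}+\zeta.$$
Proposition 9, with parameters $1/2$ and $\zeta'$, gives a matrix $A$ with at most $C_0n(m/n)^\lambda$ rows, where we may take $C_0\ge1$.

Put $k=\lceil(C_0/\eta)^{1/\lambda}\rceil$. If $n<k$, the identity has distortion at most $k^{1/r-1/p}$, which suffices. Otherwise take $m=\lfloor n/k\rfloor$. Then $A$ has at most $\eta n$ rows, and $n/m\le2k$. Following [FG], put
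$$Tx=(m^{1/p-1/r}x,\ Ax).$$
Let $U=m^{r/p-1}\|x\|_r^r$. Then $\big|\|Ax\|_r^r-\|x\|_p^r\big|\le\frac12(\|x\|_p^r+U)$, and $U\le(n/m)^{1-r/p}\|x\|_p^r$. Hence
$$\tfrac12\|x\|_p^r\le\|Tx\|_r^r\le3(n/m)^{1-r/p}\|x\|_p^r.$$
The distortion is at most $Ck^{1/r-1/p}\le C\eta^{-e_{p,r}-\zeta}$. Replacing $m^{1/p-1/r}$ by a rational approximation changes only the constant. ∎

**Proof of Theorem 2(b).** Suppose $\|x\|_p\le\|Tx\|_r\le d\|x\|_p$. The range $E\subset\mathbb R^N$ of $T$ has codimension at most $\eta n$. For $0<q\le2$ and independent signs $\epsilon_l$,
$$\mathbb E\Big\|\sum_l\epsilon_lx_l\Big\|_q^q\le\sum_l\|x_l\|_q^q.\tag{11}$$
Taking $q=p$, we obtain for all $y_1,\dots,y_t\in E$
$$\mathbb E\Big\|\sum_l\epsilon_ly_l\Big\|_r^p\le d^p\sum_l\|y_l\|_r^p.\tag{12}$$

Suppose first that $r\le1$. Every set of $N-n+1\le2\eta n$ coordinates supports a unit vector of $E$. So $E$ contains $t=\lfloor1/(2\eta)\rfloor$ disjointly supported unit vectors. Inequality (12) gives $d\ge t^{1/r-1/p}$.

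Now suppose that $r>1$. Put $t=\lfloor c\eta^{-r/(2-r)}\rfloor$, with $c=c(r)\le1/4$ small. We may assume $t\ge1$, since $d\ge1$. The hypothesis on $n$ gives $t\le N/4$.

Let $P$ be the orthogonal projection onto $E^\perp$. Its trace is at most $\eta N$, so $P_{ii}\le2\eta$ for at least $N/2$ indices. Choose $t$ disjoint sets of $h=\lfloor N/(2t)\rfloor\ge N/(4t)$ such indices. By averaging over signs, the $l$th set supports a vector $z_l$ with $h$ entries $\pm1$ and $\|Pz_l\|_2^2\le2\eta h$. For small $c$,
$$\|Pz_l\|_r\le N^{1/r-1/2}\sqrt{2\eta h}\le(4t)^{1/r-1/2}\sqrt{2\eta}\;h^{1/r}\le\tfrac12h^{1/r}.$$
The vectors $y_l=z_l-Pz_l$ belong to $E$ and satisfy $\|y_l\|_r\le2h^{1/r}$. Applying (11) with $q=r$ to the $Pz_l$ gives
$$\mathbb E\Big\|\sum_l\epsilon_ly_l\Big\|_r\ge(th)^{1/r}-\tfrac12(th)^{1/r}.$$
Now (12) gives $d\ge\frac14t^{1/r-1/p}$. In both cases, $d\ge c(p,r)\eta^{-e_{p,r}}$. ∎

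## 8. The Euclidean case

We follow Indyk's scheme [In] of alternating incoherent bases with extractors, formulated in terms of mass distributions as in [FHS]. In that scheme, each stage multiplies the dimension by the number of extractor seeds. We avoid this cost by producing the seed from coordinates that are already present. This uses the tensor powers of Indyk and Szarek [IS], and is analogous to block-source extraction [NZu].

Assume that $n$ is a large power of two, and put $\ell=\log_2n$. Let $\delta$ be a negative power of two comparable to $c\varepsilon/\log\ell$, where $c$ is a small absolute constant and $\varepsilon<1$.

A *$\delta$-splitter* is a linear isometric embedding
$$V=(V_1,\dots,V_J):\ell_2^K\to(\ell_2^{K'})^J$$
such that, for each unit vector $x$, the distribution $(\|V_jx\|_2^2)_j$ is within $\delta$ of uniform. Its *block size* is $K'$, and its *redundancy* is $JK'/K$. We use two elementary properties.

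- Applying a $\delta'$-splitter to every block of a $\delta$-splitter gives a $(\delta+\delta')$-splitter. The redundancies multiply.
- If $V$ is a $\delta$-splitter, so is $V\otimes\mathrm{Id}$, by convexity of total variation distance.

### A small splitter

Let $d$ be a power of two with $\ell^{1/4}\le d<2\ell^{1/4}$. Let $h$ be the least power of two exceeding $C\delta^{-6}$.

On $(\ell_2^h)^d$, consider the norm $f(y)=d^{-1/2}\sum_j\|y_j\|_2\le\|y\|_2$. A standard Gaussian vector in $\mathbb R^h$ has expected length at least $\sqrt{h-1}$, so the spherical mean of $f$ is at least $\sqrt{1-1/h}$. By (F5), there is a $d$-dimensional subspace on whose unit sphere $f\ge1-\delta^2/8$.

By Cauchy–Schwarz, the distance of $(\|y_j\|_2^2)_j$ from uniform is at most $\sqrt{1-f(y)^2}$ for unit $y$. Hence a $\delta/2$-splitter $\ell_2^d\to(\ell_2^h)^d$ exists.

Enumerate a fine net of isometric embeddings, and test each on a fine net of the sphere. This finds a $\delta$-splitter $G:\ell_2^d\to(\ell_2^h)^d$ in time
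$$\exp\big(O(d^2h\log(dh/\delta))\big)=n^{o(1)}.$$
By the two properties above,
$$G^{\otimes t}:\ell_2^{d^t}\to(\ell_2^{h^t})^{d^t}\quad\text{is a }t\delta\text{-splitter}.\tag{13}$$

### One stage

**Lemma 10.** There are absolute constants $C$ and $C_1\in\mathbb N$ with the following property. For every power of two $K$ with $\ell^{C_1}\le K\le n$, there is an explicit $C\delta$-splitter on $\ell_2^K$ with redundancy at most $\delta^{-C}$. Its block size is a power of two at most $K^{0.9}$.

*Proof.* Fix an absolute integer $t$ so large that $A=d^t$ is at least $4/\delta$, and at least the number of seeds in (F4) for every $b\le\ell$. This is possible because $1/\delta\le\ell$. By ignoring extra seed bits, we may use $[A]$ as the seed set. Take $C_1\ge\max\{4t,40\}$, so that $A\le K^{1/4}$.

*Step 1: spread the mass.* Identify $\ell_2^K$ with $L_2(\mathbb F_K)$. Expand a unit vector in $L=4/\delta$ of the bases in Lemma 6, and divide by $\sqrt L$. This is an isometric embedding into $\ell_2^{LK}$. By Lemma 6, any set of at most $\sqrt K$ coordinates carries squared mass at most $3/L\le\delta$.

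Arrange the coordinates in $U=LK/A$ rows of length $A$. Note that $K^{3/4}\le U\le K$. Let $\pi(u)$ be the squared mass of row $u$. The rows with $\pi(u)>K^{-1/4}$ contain at most $AK^{1/4}\le\sqrt K$ coordinates. So $\pi$ is within $\delta$ of a distribution whose atoms are at most $2K^{-1/4}$.

*Step 2: produce the seed.* Apply (13) to every row. The result consists of *cells* $(u,a)\in[U]\times[A]$, each of dimension $h^t$. The distribution of squared mass on the cells is within $t\delta$ of the product of $\pi$ and the uniform distribution on $[A]$.

*Step 3: regroup the cells.* Apply (F4) with $b=\log_2U$ and $k=\lfloor\frac14\log_2K\rfloor-1$. Give cell $(u,a)$ the label $\mathrm{Ext}(u,a)$. There are $J=2^{\lfloor k/2\rfloor}\ge K^{1/8}/4$ labels. The distribution of mass on the labels is within $(t+2)\delta$ of uniform. This step does not increase the dimension.

*Step 4: equalize the blocks.* Call a label overfull if it has more than $2UA/J$ cells. The extractor property for the uniform source shows that at most a fraction $\delta$ of the labels are overfull. These labels therefore carry mass at most $(t+3)\delta$.

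Move their excess cells to other labels, so that every label has at most $2UA/J$ cells. This reassignment does not depend on the vector. Pad each block with zeros to exactly $2UA/J$ cells.

We obtain a $(2t+5)\delta$-splitter with redundancy $2Lh^t\le\delta^{-C}$. Its block size is
$$2Lh^tK/J\le8Lh^tK^{7/8}\le K^{0.9},$$
because $8Lh^t\le\ell\le K^{1/40}$ for large $n$. ∎

### Proof of Theorem 3

Start with $K=n$, and apply Lemma 10 to all blocks until their size is less than $\ell^{C_1}$. This takes $O(\log\ell)$ stages. Pad each block to dimension $d^{4C_1}$, and apply (13) once more.

The result is an $O(\delta\log\ell)$-splitter $V=(V_1,\dots,V_J)$. Its block size is $h'=h^{4C_1}=(\log\ell)^{O(1)}$, and its redundancy is
$$\delta^{-O(\log\ell)}\ell^{O(1)}=\exp\big(O(\log\ell\cdot\log\log\ell)\big).$$
By the choice of $\delta$, it is an $\varepsilon/10$-splitter. For a unit vector $x$, put $\pi_j=\|V_jx\|_2^2$. Then
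$$1\ge J^{-1/2}\sum_j\|V_jx\|_2\ge\sum_j\min\{\pi_j,1/J\}\ge1-\varepsilon/10.$$

Finally, embed each block into $\ell_1^{C(\varepsilon)h'}$ with distortion $1+\varepsilon/10$. Such a map exists by (F5), and a search over nets finds one in time $\exp((\log\ell)^{O(1)})=n^{o(1)}$.

The construction composes $O(\log\ell)$ matrices of polynomial size, all but the last of which are isometric embeddings. Computing their entries to precision $n^{-C}$ changes the distortion by $o(1)$. This proves Theorem 3. ∎
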